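\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\newcommand\bZ{{\mathbb Z}}
\newcommand\bC{{\mathbb C}}
\newcommand\bF{{\mathbb F}}
\newcommand\bP{{\mathbb P}}
\newcommand\bA{{\mathbb A}}
\newcommand\cA{{\mathcal A}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cX{{\mathcal X}}
\newcommand\fV{{\mathfrak V}}
\newcommand\wB{{\widetilde B}}
\newcommand\et{{\textup{\'et}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
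\newtheorem{remark}[theorem]{Remark}

\title[Todd denominators and the IHC]{Todd denominators and the integral Hodge conjecture for abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{Primary 14C30, 14K10, 14C25; Secondary 14D06, 14F42}
\keywords{Integral Hodge conjecture, abelian varieties, polarization types, invariant cycles, motivic cohomology}

\begin{abstract}
Let $T_m$ be the denominator of the $m$-th Todd polynomial. We prove that a very general abelian variety of type $(d_1,\dots,d_g)$, with $2g\geq (k+1)^3$, satisfies the integral Hodge conjecture in all codimensions $\leq k$ if and only if $T_{j-i-1}$ divides $d_j/d_i$ for all $i<j\leq k+1$. The condition is sufficient for every $g$.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\bC$. A polarized abelian variety $(X,\theta)$ of type $(d_1,\dots,d_g)$, where $d_1\mid\cdots\mid d_g$, carries the \emph{minimal classes}
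\[
\mu_k\coloneqq \frac{\theta^k}{k!\,d_1\cdots d_k}\in H^{2k}(X,\bZ).
\]
They are indivisible, and by \cite{mattuck} they generate the groups of integral Hodge classes when $(X,\theta)$ is very general. For such $X$, the integral Hodge conjecture in codimension $k$ says that $\mu_k$ is algebraic.

The conjecture holds for abelian threefolds \cite{grabowski} and for curve classes on Jacobians \cite{BdGF}. For very general principally polarized $X$ with $g\geq 4$, Engel, de Gaay Fortman and Schreieder \cite{EGFS} showed that it fails in each codimension $2\leq k\leq g-1$. In \cite{A6} they proved that the least algebraic multiple $N_g$ of $\mu_{g-1}$ equals $6$ for $g=6$, where their obstruction meets a Prym--Tyurin construction. Engel and Schreieder \cite{ES} then showed that for $k<g$, every algebraic multiple of $\mu_k$ is divisible by all primes $p\leq (k+1)/2$. These obstructions concern principal polarizations, and constructions that match them are known in only a few cases.

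\begin{question}
For which types $(d_1,\dots,d_g)$ does the very general polarized abelian variety satisfy the integral Hodge conjecture?
\end{question}

We give a construction and an obstruction which match at every prime. They answer the question in codimensions up to any given $k$, once $g$ is large. The answer involves the denominators $T_m=\prod_p p^{\lfloor m/(p-1)\rfloor}$ of the Todd polynomials:
\[
\begin{array}{|c|c|c|c|c|c|c|}
\hline
m&0&1&2&3&4&5\\ \hline
T_m&1&2&12&24&720&1440\\ \hline
\end{array}
\]
Put $\gamma(k)\coloneqq (k+1)\bigl(\binom k2+1\bigr)$, so that $\gamma(k)\leq (k+1)^3/2$ for $k\geq 1$.

\begin{theorem}\label{main}
Let $k\geq 1$ and $g\geq\gamma(k)$. A very general abelian variety of type $(d_1,\dots,d_g)$ satisfies the integral Hodge conjecture in all codimensions $\leq k$ if and only if
\begin{equation}\label{todd}
T_{j-i-1}\ \text{ divides }\ d_j/d_i
\end{equation}
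for all $1\leq i<j\leq k+1$.
\end{theorem}

For example, when $g\geq 16$ the conjecture holds in codimensions $\leq 3$ exactly if $d_3/d_1$ and $d_4/d_2$ are even and $12$ divides $d_4/d_1$. For all codimensions at once, we have:

\begin{theorem}\label{all}
Let $X$ be a very general abelian variety of type $(d_1,\dots,d_g)$.
\begin{enumerate}
\item If \eqref{todd} holds for all $i<j$, then $X$ satisfies the integral Hodge conjecture in every codimension.
\item If $X$ satisfies the integral Hodge conjecture in every codimension, then \eqref{todd} holds for all $i<j$ with $\gamma(j-i)\leq g$.
\end{enumerate}
\end{theorem}

Thus the conjecture is true in every dimension for the type $(1,2,12,24,720,\dots)$, and the growth of this type is asymptotically optimal at each prime.

\begin{corollary}\label{cor}
\begin{enumerate}
\item Every abelian variety whose ring of rational Hodge classes is generated by a polarization is isogenous to one which satisfies the integral Hodge conjecture in every codimension.
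\item Fix a prime $p$. Among the types whose very general member satisfies the integral Hodge conjecture in every codimension, the least value of $v_p(d_g/d_1)$ is $g/(p-1)+O(g^{2/3})$.
\end{enumerate}
\end{corollary}

The type $(1,1,1)$ shows that Theorem \ref{main} needs a lower bound on $g$. We do not know the best bound, and the pairs with $\gamma(j-i)>g$ are left open in Theorem \ref{all}. We also do not determine the numbers $N_g$ asked for in \cite{A6}; see Remark \ref{N7} for $N_7$.

The cycles are built in Section \ref{sec:cycles}, from products of homogeneous projective bundles \cite{brion}. The construction is related to Karpenko's use of Segre embeddings of Severi--Brauer varieties \cite{karpenko}.

For the obstruction we follow the plan of \cite{EGFS}: degenerate in several parameters, and read off a combinatorial constraint from the limit. As there, the difficulty is that a cycle spreads out only after an uncontrolled base change. We deal with it in Section \ref{sec:invariant} by an invariant cycle theorem for algebraic classes with finite coefficients (Theorem \ref{ict}). It applies in any codimension and modulo any prime power, provided that the discriminant divisors are contracted to points of varieties of large dimension. Invariant cycle theorems can fail over $\bZ$ for general classes \cite{AGZ}. Our proof uses the acyclicity and ind-perversity of absolute integral closures \cite{bhatt,BBLSZ}, and it tests local acyclicity on valuation rings, as in \cite{HS}. In Section \ref{sec:proof} we finish with equivariant localization and a finite difference identity, which takes the place of the test functions of \cite{ES}.

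\section{Projective bundles and minimal classes}\label{sec:cycles}

In this section, $(X,\theta)$ is any polarized abelian variety of type $(d_1,\dots,d_g)$, and $1\leq k<g$.

\begin{proposition}\label{segre}
For $i\leq k$, let $\nu_i$ be a positive divisor of $d_{k+1}/d_i$. Choose a partition $\{1,\dots,k\}=\bigsqcup_a S_a$, and put $n_a=\prod_{i\in S_a}\nu_i$ and $N=k+\sum_a(n_a-1)$. Then
\[
\frac{N!}{\prod_a n_a!}\,\mu_k
\]
is algebraic.
\end{proposition}

\begin{proof}
Let $x_i,y_i$ be a symplectic basis of $H_1(X,\bZ)$ with $\theta(x_i,y_i)=d_i$. Put $h=\theta/d_{k+1}$ and $m_i=d_{k+1}/d_i$. Let $f\colon X'\to X$ be the isogeny for which $H_1(X',\bZ)$ has the basis $m_ix_i,\nu_iy_i$ for $i\leq k$ and $x_i,y_i$ for $i>k$. Its degree is $\prod_{i\leq k}m_i\nu_i$. The form $h$ is integral on this lattice, so $f^*h=c_1(L)$ for a line bundle $L$.

The points $(m_i/\nu_i)x_i$ and $y_i$, for $i\leq k$, generate a subgroup $G\simeq\prod_{i\leq k}(\bZ/\nu_i)^2$ of $\ker f$. They pair integrally with $H_1(X',\bZ)$ under $h$, so translation by $G$ preserves the isomorphism class of $L$. The commutator pairing of $L$ is $\exp(\pm2\pi\sqrt{-1}\,h)$, see \cite[Ch.~6]{BL}. Hence distinct factors of $G$ are orthogonal, and the two generators of the $i$-th factor pair to a primitive $\nu_i$-th root of unity.

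Let these two generators act projectively on $V_i=\bC^{\nu_i}$, by the cyclic shift and by $\operatorname{diag}(1,\omega_i,\omega_i^2,\dots)$, where $\omega_i$ is a primitive $\nu_i$-th root of unity. Then $G$ acts on
\[
F=\prod_a\bP\Bigl(\bigotimes_{i\in S_a}V_i\Bigr)=\prod_a\bP^{n_a-1}.
\]
Choose the $\omega_i$ so that the commutator pairing of $\mathcal O_F(1,\dots,1)$ is inverse to that of $L$. The lifts of elements of $G$ to $L\boxtimes\mathcal O_F(1,\dots,1)$ then form a commutative extension of $G$ by $\bC^*$, which splits. As $G$ acts freely on $X'\times F$, this bundle descends to a line bundle $H$ on $P=(X'\times F)/G$. For the projection $\pi\colon P\to X$, the multinomial theorem gives
\[
\pi_*\,c_1(H)^N=\frac{\deg f}{|G|}\cdot\frac{N!}{k!\prod_a(n_a-1)!}\,h^k .
\]
Since $\deg f/|G|=\prod_i m_i/\prod_a n_a$, this is the class in the statement.
\end{proof}

\begin{corollary}\label{suff}
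If $T_{k-i}$ divides $d_{k+1}/d_i$ for all $i\leq k$, then $\mu_k$ is algebraic.
\end{corollary}

\begin{proof}
For a prime $p$, take $\nu_i=p^{\lfloor (k-i)/(p-1)\rfloor}$ and the partition into singletons, so that $N=\sum\nu_i$. Each power of $p$ occurs at most $p-1$ times in this sum, so no carries occur in base $p$. By Kummer's theorem, $N!/\prod\nu_i!$ is prime to $p$. The ideal of integers $m$ for which $m\mu_k$ is algebraic therefore lies in no $p\bZ$.
\end{proof}

\begin{remark}\label{N7}
A principally polarized $7$-fold has a cover of degree $q$ and type $(1,\dots,1,q)$, and pushforward multiplies $\mu_6$ by $q$. Apply Proposition \ref{segre} with $q=3$ and $(n_a)=(9,9,3,3)$, and with $q=4$ and $(n_a)=(16,8,4,1)$. We have $v_3(26!/(9!^2\,3!^2))=0$ and $v_2(31!/(16!\,8!\,4!))=1$. As $N_7\mid 6!$, it follows that $N_7\mid 120$.
\end{remark}

\section{Nodal families and their invariant cycles}\label{sec:invariant}

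\subsection{The invariant cycle theorem}
Fix a prime power $p^r$ and put $\Lambda=\bZ/p^r$. For $1\leq s\leq n$, let $B_s$ be a normal affine variety with a point $v_s$. Let $\wB_s\to B_s$ be projective and birational, with $\wB_s$ normal, and suppose that the fiber over $v_s$ is the support of an effective Cartier divisor $D_s$. Put $B=\prod B_s$ and $\wB=\prod\wB_s$. We also write $D_s$ for pullbacks of $D_s$.

\begin{definition}\label{nodal}
A projective morphism $f\colon\cX\to\wB$ is \emph{oriented nodal} if it comes with the following data, for each $s$:
\begin{enumerate}
\item a closed subset $Z_s\subset\cX$, and an \'etale map $U_s\to\cX$ which is an isomorphism over $Z_s$;
\item effective Cartier divisors $\Delta_s^\pm$ on $U_s$, with sum $f^*D_s$, whose supports meet exactly along $Z_s$.
\end{enumerate}
For each $z\in\cX$, with $I=\{s: z\in Z_s\}$, we require that local equations $x_s,y_s,t_s$ of $\Delta_s^+,\Delta_s^-,D_s$ with $x_sy_s=t_s$ define a map, smooth at $z$, from the fiber product over $\cX$ of the $U_s$, $s\in I$, to
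\[
\{x_sy_s=t_s\text{ for }s\in I\}\subset\bA^{2|I|}\times\wB.
\]
For $I=\emptyset$, this means that $f$ is smooth at $z$.
\end{definition}

\begin{theorem}\label{ict}
Let $f$ be oriented nodal, and assume that $\dim B_s>\binom{n-1}2$ for all $s$. Let $\alpha$ be a section of $R^{2k}f_*\bZ$ over $\wB\setminus\bigcup D_s$ which is algebraic on each fiber. Then for every $o\in\bigcap D_s$, there is a class in $H^{2k}(\cX_o,\Lambda)$ which specializes to $\alpha$ mod $p^r$ on the nearby smooth fibers.
\end{theorem}

The proof occupies the rest of this section. For $I\subset\{1,\dots,n\}$, put $D_I=\bigcap_{s\in I}D_s$ and $Z_I=\bigcap_{s\in I}Z_s$. Let $B_I\subset B$ be the locus where the $s$-th coordinate is $v_s$ for all $s\in I$, so that $D_I$ is the preimage of $B_I$.

The idea is as follows. The obstructions to extending a cycle lie in the motivic cohomology of the $Z_I$, one degree above the Chow groups, and they vanish at points where $Z_I$ is smooth over the base. The hypothesis on $\dim B_s$ makes the set of such points highly connected after any base change, and this lets us glue.

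For a quasi-compact and quasi-separated $\bC$-scheme $S$, let $\DM(S)$ be the stable $\infty$-category of motivic spectra over $S$ which are modules over the pullback of $H\Lambda$ from $\bC$. We use localization, Nisnevich excision, smooth and proper base change, the projection formula and continuity \cite{CD19}, \cite[App.~C]{hoyois}, as well as \'etale realization \cite{CD16}. If $Z$ is smooth over a field, then by \cite[Lecture 19]{MVW},
\begin{equation}\label{chow}
H^{2k}(Z,\Lambda(k))=\CH^k(Z)/p^r,\qquad H^i(Z,\Lambda(k))=0\quad\text{for }i>2k.
\end{equation}
Limits and colimits of complexes are homotopy limits and colimits.

\subsection{A cube of locally acyclic complexes}
Choose an integral finite cover $B'\to\wB$ on which $D_s=p^rD_s'$ for Cartier divisors $D_s'$, and pull everything back to $B'$. On $U_s\setminus Z_s$ the divisors $\Delta_s^\pm$ are disjoint, so $\Delta_s^+$ is $p^r$ times the part of $f^*D_s'$ supported on it. Hence $\mathcal O(\Delta_s^+)$ has a distinguished $p^r$-th root away from $Z_s$. The first Chern class, together with this root and excision, gives a class
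\[
c_s\in H^2_{Z_s}(\cX_{B'},\Lambda(1)).
\]
View it as a map $\Lambda_{Z_s}(-1)[-2]\to\Lambda$, and let $K_s$ be its cone. Then $\Lambda$ is the fiber of the map $K_s\to\Lambda_{Z_s}(-1)[-1]$. The tensor product of these $n$ maps is a cube in $\DM(\cX_{B'})$, with total fiber $\Lambda$ and with vertices
\[
K_I\coloneqq\Lambda_{Z_I}(-|I|)[-|I|]\otimes\bigotimes_{s\notin I}K_s .
\]
We use the same notation for its \'etale realization.

\begin{lemma}\label{acyclic}
Let $V$ be a valuation ring with algebraically closed fraction field $\kappa$, and let $\Spec V\to B'$ have image in $D_I$. Then
\[
R\Gamma(\cX_V,K_I(k))\to R\Gamma(\cX_\kappa,K_I(k))
\]
is an isomorphism, in both motivic and \'etale cohomology. The \'etale complex $Rf_*K_I$ has locally constant cohomology sheaves on $D_I\subset B'$.
\end{lemma}

\begin{proof}
We treat motivic cohomology; the \'etale proof is the same. For $\pi\colon Y\to S$, call $K\in\DM(Y)$ \emph{acyclic} over $S$ if, after any base change of $S$, the map
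\begin{equation}\label{exchange}
K\otimes\pi^*j_*\cG\to j_*(K\otimes\pi^*\cG)
\end{equation}
is an isomorphism for all affine $j\colon S'\to S$ and all $\cG\in\DM(S')$. This property is Nisnevich local on $Y$. It is preserved by smooth pullback, by closed pushforward and by external tensor products over $S$.

\emph{Step 1: $K_I$ is acyclic over $D_I$.} By Definition \ref{nodal}, it suffices to treat one node. So let $Y=\{xy=u^{p^r}z^2\}\subset\bP^2_S$ with $u\in\mathcal O(S)$, let $Z$ be the locus $x=y=0$, and let $K$ be the cone of the class $c$ defined as above. By smooth base change, the cone of \eqref{exchange} is supported on $Z$. As $Z\to S$ is a closed immersion, we may test \eqref{exchange} after applying $\pi_*$. By proper base change and the projection formula, it is then enough to show that $1$ and the class of the section $(1:0:0)$ give an isomorphism
\[
\Lambda\oplus\Lambda(-1)[-2]\to\pi_*K.
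\]
We may take $S=\bA^1$ with coordinate $u$, and check this over $u\neq0$ and over $u=0$. Over $u\neq 0$, $Y$ is a $\bP^1$-bundle. Over $u=0$, it is a union of two lines, on which the section has degrees $(1,0)$ and $c$ has degrees $(1,-1)$. These vectors form a basis of $\Lambda^2$.

\emph{Step 2: $j_*\Lambda=\Lambda$ for $j\colon\Spec\kappa\to\Spec V$.} By continuity, we must show that for $Y$ smooth and affine over $V$, inverting a nonzero $t\in V$ does not change $H^*(Y,\Lambda(*))$. By resolution of singularities, $V$ is a filtered union of smooth $\bC$-algebras $A$ with a smooth map $(u_1,\dots,u_m)\colon\Spec A\to\bA^m$ such that $t$ is a unit times a monomial in the $u_i$. We may assume that $Y$ is defined over $A$. The inclusion $A\subset V$ factors through
\[
A_\infty=A\otimes_{\bC[u_1,\dots,u_m]}\bC[u_1^{1/p^\infty},\dots,u_m^{1/p^\infty}],
\]
so it suffices to prove the claim over $A_\infty$. Remove the divisors $u_i=0$ one at a time. At each finite stage of the tower, cohomology with support in the reduced divisor is generated, over the cohomology of that divisor, by its fundamental class. The transition maps multiply this class by $p$, so the colimit vanishes.

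Steps 1 and 2 give $K_I=j_*j^*K_I$ on $\cX_V$, which is the first assertion. It shows that all specialization maps of the constructible complex $Rf_*K_I$ on $D_I$ are isomorphisms, whence the second.
\end{proof}

\subsection{Sheaves on the space of valuations}
Let $R$ be the henselization of $B$ at $(v_1,\dots,v_n)$, and let $\Omega$ be an algebraic closure of its fraction field. Embed the function field of $B'$ in $\Omega$. From now on, $B_I$ denotes the corresponding closed subset of $\Spec R$. Let $S_\lambda$ run through the integral projective $R$-schemes over $B'$ whose function field is a finite subextension of $\Omega/\operatorname{Frac}R$. The limit
\[
\fV=\lim_\lambda |S_\lambda|
\]
is the space of valuation rings of $\Omega$ containing $R$. It is spectral, of finite Krull dimension, and has a generic point $\eta$.

A point $w\in\fV$ has an algebraically closed residue field $\kappa(w)$. Its closure $\overline w$ is the limit of the closures $\overline w_\lambda\subset S_\lambda$ of its images, and the local rings of $\overline w$ are valuation rings of $\kappa(w)$. \'Etale cohomology of such limits means the colimit over $\lambda$. Since these local rings are strictly henselian and $\overline w$ is irreducible, we have
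\begin{equation}\label{aic}
R\Gamma_\et(O,A)=A
\end{equation}
for every finite $\Lambda$-module $A$ and every nonempty quasi-compact open $O\subset\overline w$; cf.\ \cite[Prop.~3.10]{bhatt}.

We take sheaves on $\fV$ for the \emph{inverse topology}. A basis of open sets consists of the preimages $C$ of closed subsets of the $S_\lambda$. Let $C_\lambda\subset S_\lambda$ be the image of $C$. Let $\cF_I$ be the complex of sheaves associated to
\[
C\mapsto\colim_\lambda R\Gamma(\cX_{C_\lambda},K_I(k)),
\]
and let $\cF_I^\et$ be its \'etale analogue. In both cases the stalk at $w$ is obtained by replacing $C_\lambda$ with $\overline w_\lambda$. Put
\[
E_I\coloneqq\colim_\lambda R\Gamma_\et(\cX_{S_\lambda},K_I(k)).
\]

\begin{lemma}\label{stalks}
\begin{enumerate}
\item If $w$ lies over $B_I$, then $(\cF_I)_w=R\Gamma(\cX_{\kappa(w)},K_I(k))$.
\item The natural map from the constant complex $E_I$ to $\cF_I^\et$ is an isomorphism. The complex $E_I$ is bounded, with finite cohomology, and $E_\emptyset=R\Gamma_\et(\cX_\Omega,\Lambda(k))$.
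\end{enumerate}
\end{lemma}

\begin{proof}
(1) The assignment $O\mapsto\colim R\Gamma(\cX_{O_\lambda},K_I(k))$ is a Zariski sheaf on $\overline w$. It maps to the constant sheaf with value $R\Gamma(\cX_{\kappa(w)},K_I(k))$. By continuity and Lemma \ref{acyclic}, this map is an isomorphism on stalks. As $\overline w$ has finite Krull dimension, it is an isomorphism \cite[Sec.~3]{CM}. Now take global sections on the irreducible space $\overline w$.

(2) The schemes $S_\lambda$ and $D_I\subset S_\lambda$ are proper over the henselian ring $R$, and have the same reduced closed fiber. So they have the same finite \'etale covers, and each such cover splits for some larger $\lambda$. By Lemma \ref{acyclic}, the cohomology sheaves of $Rf_*K_I$ are therefore constant on $D_I\subset S_\lambda$ for large $\lambda$. For any $w$, proper base change and \eqref{aic} give $R\Gamma_\et(\overline w\cap D_I,A)=R\Gamma_\et(\overline w,A)=A$. Comparing this with the case $w=\eta$ proves (2).
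\end{proof}

\subsection{A depth estimate}
Let $Q_I\subset\fV$ be the set of $w$ whose image in $\Spec R$ is a point of $B_I$ of codimension at most $\binom{|I|}2$ in $B_I$. In particular, $Q_\emptyset=\{\eta\}$.

By the hypothesis on $\dim B_s$, a point $w\in Q_I$ lies over no $B_{\{s\}}$ with $s\notin I$. So $Z_{I,\kappa(w)}$ is smooth, and $K_I$ restricts to $\Lambda_{Z_I}(-|I|)[-|I|]$ over $\kappa(w)$. By Lemma \ref{stalks}(1) and \eqref{chow},
\begin{equation}\label{bound}
\cF_I|_{Q_I}\ \text{ lies in degrees }\leq 2k-|I|.
\end{equation}

\begin{lemma}\label{depth}
Let $\iota\colon Q_I\to\fV$ be the inclusion, and let $A$ be a finite $\Lambda$-module. If $w\in Q_J$ with $J\subset I$, then the fiber of $A\to(R\iota_*A)_w$ lies in degrees $\geq|I|$.
\end{lemma}

\begin{proof}
Let $\Sigma$ run through the closed subsets of $B_I$ of codimension greater than $\binom{|I|}2$, including the empty set. Consider
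\[
\Psi(C)=\colim_{\lambda,\Sigma}R\Gamma_\et\bigl(C_\lambda\times_R(B_I\setminus\Sigma),A\bigr).
\]
By compactness, this depends only on $C\cap Q_I$. By the Mayer--Vietoris sequence for closed covers, it defines a sheaf of complexes in degrees $\geq0$ on the spectral space $Q_I$, with its inverse topology. The stalks of this sheaf are $A$, by \eqref{aic}. Hence $\Psi(C)=R\Gamma(C\cap Q_I,A)$, and so $(R\iota_*A)_w$ is given by the same formula with $\overline w_\lambda$ in place of $C_\lambda$. The case $J=I$ follows, and we assume $J\neq I$.

Let $W\subset\Spec R$ be the image of $\overline w$, and put $W_I=W\cap B_I$. Let $\cG$ be the colimit of the derived pushforwards of $A$ along the proper maps $\overline w_\lambda\to W$. Proper base change gives
\[
R\Gamma(W_I,\cG)=A,\qquad (R\iota_*A)_w=\colim_\Sigma R\Gamma(W_I\setminus\Sigma,\cG).
\]
So we must show that $R\Gamma_{\Sigma\cap W_I}(W_I,\cG)$ lies in degrees $\geq|I|$. We may assume that $A=\bF_p$ and $\Sigma\neq\emptyset$.

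An affine \'etale $W$-scheme pulls back to a finite disjoint union of open subsets of $\overline w$. By \eqref{aic}, $\cG$ is thus the pushforward of $A$ from a geometric generic point of $W$. It is therefore a filtered colimit of complexes $Rj_*\mathcal L$, where $\mathcal L$ is a local system on a regular dense open subset of $W$. These lie in perverse degrees $\geq\dim W$. Here all data descend to varieties, so the usual theory applies.

By Artin vanishing, restriction to the zero locus of one function lowers this bound by at most one \cite[4.1.10]{BBD}. The set $W_I$ is cut out in $W$ by $\dim B_J-\dim B_I$ functions, namely systems of parameters at $v_s$ for $s\in I\setminus J$. Hence $(Rj_*\mathcal L)|_{W_I}$ lies in perverse degrees at least
\[
\dim W-\dim B_J+\dim B_I\ \geq\ \dim B_I-\tbinom{|J|}2 .
\]
The $!$-restriction to $\Sigma\cap W_I$ satisfies the same bound, and $\dim\Sigma\leq\dim B_I-\binom{|I|}2-1$. So the local cohomology lies in degrees at least $\binom{|I|}2-\binom{|J|}2+1\geq|I|$.
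\end{proof}

\begin{proof}[Proof of Theorem \ref{ict}]
Since $\alpha$ is algebraic on the very general fiber, it is algebraic on $\cX_\Omega$. By Lemma \ref{stalks} and \eqref{chow}, the class $\alpha\in H^{2k}(E_\emptyset)$ comes from $H^{2k}((\cF_\emptyset)_\eta)$. Put
\[
\cF_I'=\tau^{\leq2k}\cF_I,\qquad L=\tau^{\geq2k}\lim_{I\neq\emptyset}E_I .
\]
\'Etale realization gives a map of cubes $\cF_I'\to E_I$, and hence a map of complexes of sheaves $\phi\colon\lim_{I\neq\emptyset}\cF_I'\to L$. We claim that its stalk $\phi_\eta$ is null.

Let $P_I=\bigcup_{J\subset I}Q_J$. These subspaces contain $\eta$ and increase with $I$. So restriction to $\eta$ factors as
\[
\RHom_\fV\Bigl(\lim_{I\neq\emptyset}\cF_I',L\Bigr)\to\colim_{I\neq\emptyset}\RHom_{P_I}(\cF_I',L)\to\RHom\Bigl(\lim_{I\neq\emptyset}(\cF_I')_\eta,L\Bigr).
\]
The middle term has a finite filtration with graded pieces $\RHom_{P_I}(\cF_I',L_I)$, where $L_I=L[|I|-1]$. It suffices to show that $\Hom_{P_I}(\cF_I',L_I)=0$ for each $I\neq\emptyset$.

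The complex $L_I$ lies in degrees $\geq2k-|I|+1$. On $P_I$, consider the triangle
\[
\Phi\to L_I\to R\iota_*L_I,
\]
where $\iota$ is the inclusion of $Q_I$. By adjunction and \eqref{bound}, there are no nonzero maps from $\cF_I'$ to $R\iota_*L_I$. By Lemma \ref{depth}, $\Phi$ lies in degrees $\geq2k+1$, so there are none to $\Phi$ either. This proves the claim.

It follows that $\alpha$ maps to zero in $H^{2k}(\lim_{I\neq\emptyset}E_I)$, so it lifts to the total fiber of the cube $(E_I)$. That is, for some $\lambda$ there is a class $\zeta\in H^{2k}_\et(\cX_{S_\lambda},\Lambda(k))$ which restricts to $\alpha$ on $\cX_\Omega$. Spread $S_\lambda$ and $\zeta$ out over an \'etale neighborhood of $(v_1,\dots,v_n)$, and choose a closed point over $o$. The restriction of $\zeta$ to the fiber $\cX_o$ at this point specializes to $\alpha$ on some smooth fibers arbitrarily close to $\cX_o$. As $\wB$ is normal, the complement of $\bigcup D_s$ is locally connected near $o$, so the same holds on all nearby smooth fibers.
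\end{proof}

\section{Proof of the main result}\label{sec:proof}

The necessity statements follow from this theorem.

\begin{theorem}\label{obstruction}
Let $p$ be a prime and put $u_t=v_p(d_t)$. Suppose that $i<j$ satisfy $g\geq\gamma(j-i)$ and
\begin{equation}\label{heavy}
p^{u_i}+p^{u_{i+1}}+\dots+p^{u_{j-1}}\geq p^{u_j+1}.
\end{equation}
Then $\mu_{j-1}$ is not algebraic on a very general abelian variety of type $(d_1,\dots,d_g)$.
\end{theorem}

Until the end of its proof, we use the notation
\[
n=j-i+1,\qquad q=p^{u_j-u_i+1},\qquad \ell=p^{u_g+2},
\]
and we put $w_s=p^{u_{i+s-1}-u_i}$ for $1\leq s<n$ and $w_n=1$. Then \eqref{heavy} reads $w_1+\dots+w_{n-1}\geq q$, and it forces $n\geq3$. Let
\[
M=\Bigl\{a\in\bZ^n:\ \sum_s w_sa_s\equiv0\bmod q\Bigr\}\supset\ell\,\bZ^n .
\]

\subsection{Equivariant classes on a product of polygons}
Let $C$ be the cycle of $\ell$ copies of $\bP^1$, with components and nodes indexed by $\bZ/\ell$. The group $\bZ/\ell$ acts by rotation, and $\bZ/p$ acts on every component through multiplication by a fixed primitive $p$-th root of unity. So
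\[
G_0\coloneqq\bZ/p\times M/\ell\,\bZ^n
\]
acts on $C^n$, with $\bZ/p$ acting diagonally.

\begin{proposition}\label{polygon}
The degree on $C^{n-1}\times\{\mathrm{pt}\}$ of any class $\zeta\in H^{2n-2}_{G_0}(C^n,\Lambda)$ lies in $p\,\ell^{n-1}\Lambda$.
\end{proposition}

\begin{proof}
The degree of $\zeta$ on a component of $C^{n-1}\times\{\mathrm{pt}\}$ does not depend on the point, because $C$ is connected. Since $w_n=1$, the lattice $M$ projects onto the first $n-1$ coordinates. Hence $\zeta$ has the same degree $b\in\Lambda$ on all $\ell^{n-1}$ components. We must show that $b\equiv0\bmod p$, and we reduce $\zeta$ mod $p$.

Let $t\in H^2(B(\bZ/p),\bF_p)$ be the first Chern class of the character above. An $n$-tuple of nodes $a\in(\bZ/\ell)^n$ is fixed by $\bZ/p$, and the restriction of $\zeta$ to it is a multiple of $t^{n-1}$. The coefficient is invariant under $M$. It is therefore of the form $\varphi(\sum w_sa_s)$ for a function $\varphi\colon\bZ/q\to\bF_p$.

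Restrict $\zeta$ to the product $(\bP^1)^{n-1}\times\{\text{node}\}$ whose fixed points are the tuples $(\epsilon,0)$ with $\epsilon\in\{0,1\}^{n-1}$. Its equivariant cohomology is free over $H^*(B(\bZ/p),\bF_p)$ on the squarefree monomials in classes $\xi_1,\dots,\xi_{n-1}$. Here $\xi_s$ is the class of one fixed point of the $s$-th line; it restricts to $\pm t$ there and to $0$ at the other. So the alternating sum over the fixed points picks out the coefficient $b$ of $\xi_1\cdots\xi_{n-1}$. If $\sigma$ is the shift operator on functions on $\bZ/q$, this gives
\[
\pm b\equiv\sum_\epsilon(-1)^{|\epsilon|}\,\varphi\Bigl(\sum_{s<n}w_s\epsilon_s\Bigr)=\Bigl(\prod_{s<n}(1-\sigma^{w_s})\,\varphi\Bigr)(0).
\]
The $w_s$ are powers of $p$, so the operator equals $(1-\sigma)^{w_1+\dots+w_{n-1}}$. By \eqref{heavy}, it is a multiple of $(1-\sigma)^q=1-\sigma^q=0$.
\end{proof}

\subsection{Building the family}\label{sec:family}
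As $g\geq\gamma(n-1)$, we can write $g-n=e_1+\dots+e_n$ with all $e_s\geq\binom{n-1}2$. Choose an elliptic curve $F_t$ for each of the $g-n$ indices $t\notin[i,j]$. Group these curves into products $A_1',\dots,A_n'$ of dimensions $e_1,\dots,e_n$. Let $E_s=\bC^*/z^{\ell\bZ}$ be a Tate curve, and put $A_s=E_s\times A_s'$, with its product principal polarization $\theta_s$. Let $x_s,y_s$ be the symplectic basis of $H_1(E_s,\bZ)$ for which $x_s/\ell$ and $y_s/\ell$ are the points $e^{2\pi\sqrt{-1}/\ell}$ and $z$. Equip $\prod A_s$ with the polarization
\[
\theta=\sum_s\ell\,p^{u_i}w_s\,\theta_s .
\]

Embed $G_0$ in $\prod E_s[\ell]$ as the group generated by $x\coloneqq(x_1+\dots+x_n)/p$ and the points $\sum a_sy_s/\ell$ with $a\in M$. The lattice of $(\prod E_s)/G_0$ has a basis consisting of the pairs
\[
\Bigl(x_s,\ \frac{y_s-w_sy_n}{\ell}\Bigr)\quad\text{for }s<n,\qquad\text{and}\qquad\Bigl(x,\ \frac{q\,y_n}{\ell}\Bigr).
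\]
Distinct pairs are orthogonal for $\theta$, and the values of $\theta$ on the pairs are $p^{u_i},\dots,p^{u_{j-1}}$ and $p^{u_j}$. If $F_t$ is a factor of $A_s'$, choose a subgroup $G_t\subset F_t[\ell]$ of order $\ell\,p^{u_i}w_s/p^{u_t}$. Then $\theta$ has degree $p^{u_t}$ on $F_t'\coloneqq F_t/G_t$. With $G=G_0\times\prod G_t$, we conclude that $\theta$ descends to a polarization of type $(p^{u_1},\dots,p^{u_g})$ on
\[
Y\coloneqq(A_1\times\dots\times A_n)/G.
\]
This remains true as $A_s$ varies in the moduli space $\cA_{e_s+1}(\ell)$ of principally polarized abelian varieties with level $\ell$ structure.

We recall the rank one degenerations over this space; see \cite[\S1]{mumford} and \cite[Ch.~V--VI]{FC}. There is a smooth partial compactification $\cA'_{e+1}(\ell)$ with smooth boundary divisor, which is projective over an open subset of the Satake compactification. The boundary of that open subset has codimension $e+1$, and the fibers over its points are abelian varieties of dimension $e$. The universal abelian scheme extends to a projective semistable family over $\cA'_{e+1}(\ell)$, whose singular fibers are cycles of $\ell$ $\bP^1$-bundles over abelian $e$-folds. Translations by the $\ell$-torsion sections extend, and they preserve the cyclic orientation. Along the curve $E_s\times A_s'$, as $z\to0$, this family is the product of $A_s'$ with the minimal model of the Tate curve. We write $o_s$ for the limit point. The fiber there is $C\times A_s'$, and $G_0$ acts on $C^n$ as in Proposition \ref{polygon}.

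Let $v$ be the image of $o_s$ in the Satake compactification. Cut an affine neighborhood of $v$ by $\dim\cA_{e_s}$ functions whose only common zero on the boundary is $v$, and take an irreducible component through $v$. It has dimension at least $e_s+1$. Its strict transform meets the boundary divisor in a nonempty divisor, which lies in the $e_s$-dimensional fiber over $v$. So the component has dimension exactly $e_s+1$. Let $B_s$ be its normalization, shrunk so that a single point $v_s$ lies over $v$. Let $\wB_s\to B_s$ be the normalized strict transform, and let $D_s$ be the pullback of the boundary. By dimension, $D_s$ maps onto the whole fiber over $v$, so it has a point above $o_s$. Let $\cX_s\to\wB_s$ be the pullback of the extended universal family.

Finally, choose a representation $V$ of $G$ and a smooth complete intersection $\Gamma\subset\bP(V)$ of dimension greater than $2g$ on which $G$ acts freely \cite[\S20]{serre}. Put
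\[
\cX=(\cX_1\times\dots\times\cX_n\times\Gamma)/G\longrightarrow\wB .
\]
This family is oriented nodal. Indeed, for each of the $\ell$ double loci of $\cX_s$, remove from $\cX_s$ the $\ell-2$ families of $\bP^1$-bundles which do not contain it. The disjoint union of these open sets is \'etale over $\cX_s$, is an isomorphism over the double loci, and carries an action of $G$. On it, the cyclic orientation splits the preimage of $D_s$ into two $G$-invariant Cartier divisors. Taking the product with the other factors and dividing by $G$ gives $U_s$ and $\Delta_s^\pm$.

\subsection{The obstruction}

\begin{proof}[Proof of Theorem \ref{obstruction}]
Put $k=j-1$, and suppose that $\mu_k$ is algebraic on a very general abelian variety of type $(d_1,\dots,d_g)$. By specialization, it is then algebraic on all abelian varieties of this type. Every $Y$ as above has a cover of this type, of a fixed degree prime to $p$. Pushing forward, we find an integer $m$ prime to $p$ such that $m\mu_k$ is algebraic on every $Y$.

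The smooth fibers of $\cX$ map to the varieties $Y$. Let $\alpha$ be the pullback of $m\mu_k$, and take $p^r=p\,\ell^{n-1}$. We have $\dim B_s=e_s+1>\binom{n-1}2$, so Theorem \ref{ict} applies. At a point above $(o_1,\dots,o_n)$, it gives a class in
\[
H^{2k}_G(X_0\times\Gamma,\Lambda),\qquad\text{where }X_0=C^n\times\prod_tF_t,
\]
which specializes to $\alpha$. By the Lefschetz theorem and the projective bundle formula, this group is $\bigoplus_aH_G^{2k-2a}(X_0,\Lambda)\,h^a$, with $h$ the equivariant hyperplane class. The decomposition is compatible with specialization. Hence the coefficient of $h^0$ is a class
\[
\zeta_0\in H^{2k}_G(X_0,\Lambda)=H^{2k}_{G_0}\Bigl(C^n\times\prod_tF_t',\Lambda\Bigr)
\]
which specializes to $m\mu_k\in H^{2k}_G(\prod A_s,\Lambda)=H^{2k}(Y,\Lambda)$. This holds at first for the nearby fibers over $\wB$. The complement of the boundary in a small ball of $\prod\cA'_{e_s+1}(\ell)$ is connected, so it also holds for the fibers with $A_s=E_s\times A_s'$.

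Let $\zeta\in H^{2n-2}_{G_0}(C^n,\Lambda)$ be the slant product of $\zeta_0$ with the homology class of $\prod_{t<i}F_t'$. The degree of $\zeta$ on $C^{n-1}\times\{\mathrm{pt}\}$ is the degree of $m\mu_k$ on $E_1\times\dots\times E_{n-1}\times\prod_{t<i}F_t'$. That degree equals
\[
m\cdot\frac{\prod_{s<n}\ell\,p^{u_i}w_s\cdot\prod_{t<i}p^{u_t}}{\prod_{t<j}p^{u_t}}=m\,\ell^{n-1},
\]
which is nonzero in $\Lambda=\bZ/p\,\ell^{n-1}$. This contradicts Proposition \ref{polygon}.
\end{proof}

\begin{lemma}\label{window}
Suppose that \eqref{todd} fails for a pair $i_0<j_0$. Then \eqref{heavy} holds for some prime $p$ and some $i_0\leq i<j\leq j_0$.
\end{lemma}

\begin{proof}
Choose $p$ and $i_0\leq i<j\leq j_0$, with $j-i$ minimal, such that
\[
c\coloneqq u_j-u_i<\lfloor(j-i-1)/(p-1)\rfloor.
\]
Then $j-i-1\geq(c+1)(p-1)$. By minimality, $u_t-u_i\geq\lfloor(t-i-1)/(p-1)\rfloor$ for $i<t<j$. Therefore
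\[
\sum_{t=i}^{j-1}p^{u_t-u_i}\geq1+(p-1)(1+p+\dots+p^c)=p^{c+1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{all}]
The classes $\mu_0$ and $\mu_g$ are algebraic. If \eqref{todd} holds for all $i<j\leq k+1$, then $\mu_1,\dots,\mu_k$ are algebraic by Corollary \ref{suff}. This proves sufficiency in Theorem \ref{main}, and Theorem \ref{all}(1).

Conversely, suppose that \eqref{todd} fails for a pair $i_0<j_0$ with $\gamma(j_0-i_0)\leq g$. The function $\gamma$ is increasing. So Lemma \ref{window} and Theorem \ref{obstruction} show that $\mu_{j-1}$ is not algebraic for some $j\leq j_0$. This proves Theorem \ref{all}(2), and necessity in Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The type $(T_0,\dots,T_{g-1})$ satisfies \eqref{todd} for all $i<j$, because $T_aT_b$ divides $T_{a+b}$. Every rational symplectic space of dimension $2g$ contains a lattice of this type, so (1) follows from Corollary \ref{suff}. The same type gives the upper bound in (2).

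For the lower bound, let $m=\lfloor g^{1/3}\rfloor$. We may assume $m\geq2$, and then $\gamma(m)\leq g$. Apply Theorem \ref{all}(2) to the pairs $(1,m+1)$, $(m+1,2m+1)$, and so on. This gives
\[
v_p(d_g/d_1)\geq\Bigl\lfloor\frac{g-1}m\Bigr\rfloor\Bigl\lfloor\frac{m-1}{p-1}\Bigr\rfloor=\frac g{p-1}+O(g^{2/3}).\qedhere
\]
\end{proof}

\end{document}
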